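\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\oC}{\mathcal{C}}
\newcommand{\oD}{\mathcal{D}}
\newcommand{\oE}{\mathcal{E}}
\newcommand{\oH}{\mathcal{H}}
\newcommand{\oI}{\mathcal{I}}
\newcommand{\oX}{\mathcal{X}}
\newcommand{\oY}{\mathcal{Y}}
\newcommand{\oZ}{\mathcal{Z}}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\sma}{\wedge}
\newcommand{\term}[1]{\textit{#1}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
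\newtheorem{defn}[equation]{Definition}
\newtheorem{cons}[equation]{Construction}
\newtheorem{notn}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[A converse to factorization homology]
{A converse to factorization homology, and norms for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every natural symmetric monoidal operation on little
$d$-disk algebras is factorization homology over an essentially unique
smooth $d$-manifold, provided that the space underlying the operation is
a finite complex of dimension at most $d-3$. This identifies the
essential image of embedding calculus in its range of convergence. It
implies that, in this range, higher Hochschild homology along a closed
manifold extends naturally and multiplicatively to little $d$-disk
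algebras if and only if the manifold has a piecewise linear immersion in
$\bR^d$. In codimension zero we show that a multiplicative extension
forces Poincar\'e duality. For a closed subgroup $H$ of a compact Lie
group $G$, we show that the norm $N_H^G$ can extend to little $W$-disk
algebras only if $\dim W\geq\dim G/H$, and that for connected $H$
equality forces $W$ to be the tangent representation.
\end{abstract}

\maketitle

\section*{Introduction}

For a finite group, the Hill--Hopkins--Ravenel norm \cite{HHR} is defined
on all equivariant spectra. For a closed subgroup $H$ of a compact Lie
group $G$, there is still a norm $N_H^G$ on commutative ring spectra,
namely the left adjoint of restriction. The norm from the trivial group
to the circle is $THH$ \cite{ABGHLM}, which needs only an associative
product. Blumberg, Hill, and Mandell \cite{BHM} ask what the norm should
be in general and which algebras should have one. They propose to define
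it as factorization homology over $G/H$, with input an algebra over the
little disks in the tangent representation $V=T_{eH}G/H$.

The smooth structure of $G/H$ plays no part in the commutative norm,
whose underlying spectrum is a colimit indexed on the homotopy type of
$G/H$. One may therefore wonder whether manifolds and tangent spaces
belong to the theory of norms or only to one construction of them. The
same question applies to factorization homology as a whole. Any space $X$
gives a functor $R\mapsto R\otimes X$ on commutative rings, known as
higher Hochschild homology. A parallelized $d$-manifold homotopy
equivalent to $X$ extends this to a symmetric monoidal functor on little
$d$-disk algebras \cite{HA,AF}. Are there any other extensions?

Our main result is that in codimension at least three there are none. An
operation on little $d$-disk algebras that is natural in the coefficient
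category is the bar construction on a right module $P$ over the operad.
We prove the following as Theorem~\ref{thm:main}, along with its version
for the $H$-framed manifolds of \cite{BHM}.
\par\smallskip
{\narrower\noindent
Suppose that the bar construction on $P$ is symmetric monoidal and that
$P(1)$ is homotopy equivalent to a finite complex of dimension at most
$d-3$. Then $P$ is the module of embeddings of disks in a compact
parallelized smooth $d$-manifold. The manifold can be built from handles
of index at most $d-3$, and is then unique up to isotopy
equivalence.\par}
\smallskip\noindent
So smooth manifolds with such handle decompositions can be defined in
purely algebraic terms. One consequence is that finding how much
commutativity higher Hochschild homology requires is, in this range, the
same as the immersion problem (Corollary~\ref{cor:imm}).

The manifolds $G/H$ are closed, and for them we use a different method.
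It exploits little disk algebra maps between \emph{commutative} rings, so
it applies to extensions that are defined only on spectra. For norms it
gives the following (Theorem~\ref{thm:norm}).
\par\smallskip
{\narrower\noindent
Let $W$ be a representation of $H$. If the commutative norm $N_H^G$
extends to any functor at all on little $W$-disk algebras, then
$\dim W^K\geq \dim V^K$ for every closed subgroup $K$ of $H$. If moreover
$\dim W=\dim V$ and $H$ is connected, then $W\cong V$.\par}
\smallskip\noindent
Thus the dimension of the representation in \cite{BHM} cannot be lowered,
and in infinite index the norm does not extend to all $H$-spectra. The
same method shows that if $X$ is a connected finite complex with
$H_d(X;\bZ)\neq0$, then a symmetric monoidal extension of $(-)\otimes X$
to little $d$-disk algebras forces Poincar\'e duality for $X$. When $d$
is odd and $X$ is simply connected, it forces $X$ to have the homotopy
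type of a closed parallelizable manifold (Theorem~\ref{thm:closed}).

The closest earlier work is embedding calculus. The convergence theorem
of Goodwillie, Klein, and Weiss \cite{GW,GK}, in the form given by
Boavida de Brito and Weiss \cite{BW}, says that the functor from
manifolds to right modules is fully faithful in codimension at least
three. The uniqueness in our theorem is their result, and our
contribution is existence. Krannich and Kupers \cite{KK} study the fibers
of this functor outside the range of convergence. Willwacher \cite{Wi}
describes real models of right modules that resemble configuration spaces
by means of graph complexes. We know of no earlier integral
characterization of the modules that come from manifolds. Our proof
embeds a manifold in $P$ one handle at a time, on the pattern of Wall's
construction of induced thickenings \cite{WallT}. On the equivariant
side, Hilman, Juran, and Stewart \cite{HJS} treat finite index norms for
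compact Lie groups and announce an $\infty$-categorical construction of
the general norms. Our results on norms are necessary conditions, which
apply to any construction.

We neither use nor prove the conjectures of \cite{BHM}.
Theorem~\ref{thm:main} says nothing in codimension less than three, and
Theorem~\ref{thm:closed} recognizes only a homotopy type, not the
extension itself. Sections~\ref{sec:conf}--\ref{sec:main} prove the main
theorem. Sections~\ref{sec:norm} and~\ref{sec:closed} are independent of
them, apart from Corollary~\ref{cor:stab}.

\section{Right modules and multiplicative operations}\label{sec:mod}

This section fixes terminology and states the published results needed
for the main theorem. We work with $\infty$-categories, so limits,
colimits, and fibers are the homotopy invariant ones. Manifolds are
smooth unless we say otherwise. Codimension zero embeddings between
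manifolds with boundary mean embeddings of their interiors. A compact
manifold has \term{handle dimension at most $k$} if it can be built from
handles of index at most $k$.

Let $H$ be a compact Lie group and $W$ an orthogonal representation of
dimension $d$. Following \cite[\S3]{BHM}, we write $\oD_W$ for the
$H$-equivariant little $W$-disk operad and $\oD^W_H$ for its semidirect
product with $H$. For trivial $H$ this is the little $d$-disk operad
$\oD^d$. The symmetric monoidal envelope of $\oD^W_H$ is the
$\infty$-category $\Disk^H$ of finite disjoint unions of copies of $W$
and $H$-framed embeddings. A \term{right module} is a presheaf of spaces
$P$ on $\Disk^H$. We write $P(I)$ for its value on $I\times W$ and
$\oI_P$ for its category of elements. For a $\oD^W_H$-algebra $A$ in a
presentably symmetric monoidal $\infty$-category $\oC$, the derived bar
construction is
\[
\int_PA=\colim_{U\in\oI_P}A^{\otimes\pi_0U}.
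\]
Presheaves on $\Disk^H$ form the universal such $\oC$ containing an
algebra. So the functors $\int_P$ are exactly the operations from
algebras to objects that are natural for colimit preserving symmetric
monoidal functors in $\oC$.

\begin{defn}
A right module $P$ is \term{multiplicative} if $\oI_P$ is sifted. Its
\term{underlying space} is $X=P(1)_{hH}$.
\end{defn}

An $H$-framed $d$-manifold $M$ gives the module $\oE_M$ of $H$-framed
embeddings of disks in $M$. It is multiplicative with underlying space
$M$, and its bar construction is factorization homology
\cite[\S3]{AF}, \cite[\S5.5.2]{HA}.

\begin{prop}\label{prop:sifted}
If $\int_P$ preserves finite products of algebras in spaces, then $P$ is
multiplicative. If $P$ is multiplicative, then $\int_P$ is symmetric
monoidal for every $\oC$, and for trivial $H$ it restricts to
$(-)\otimes X$ on commutative algebras.
\end{prop}

\begin{proof}
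Let $A_I$ be the free algebra in spaces on a finite set $I$. The space
$(A_I)^{\pi_0U}$ splits according to multidegree in $\bN^I$, naturally in
$U$, and the part of multidegree $(1,\dots,1)$ is
$\Disk^H(I\times W,U)$. Restricting the equivalence
$\int_P(A_I\times A_J)\to\int_PA_I\times\int_PA_J$ to these components
gives
\[
\colim_{U\in\oI_P}\bigl(\Disk^H(I\times W,U)\times\Disk^H(J\times W,U)\bigr)
\simeq P(I)\times P(J).
\]
The fiber over a pair of objects of $\oI_P$ is the classifying space of
the category of objects under both, which is therefore contractible. The
empty product shows that $\oI_P$ is nonempty. So $\oI_P$ is sifted. For
the second statement, sifted colimits commute with tensor products and
with the forgetful functor from commutative algebras, and
$\colim_{\oI_P}\pi_0U\simeq X$.
\end{proof}

\begin{rem}\label{rem:unframed}
Write $\Disk$ for $\Disk^{O(d)}$, whose maps are all smooth embeddings.
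The functor $\Disk^H\to\Disk$ is the right fibration classified by the
presheaf $\Theta$ of $H$-framings. A right $\oD^W_H$-module is therefore
the same as a presheaf on $\Disk$ with a map to $\Theta$, and the two
have the same category of elements and underlying space. Since framings
form a sheaf, $\Map(\oE_M,\Theta)$ is the space of $H$-framings of $M$.
This will let us work with presheaves on $\Disk$.
\end{rem}

A map is \term{$c$-connected} if its fibers are $(c-1)$-connected. A cube
of spaces is \term{$c$-cartesian} if its \term{gap map}, from the initial
vertex to the limit of the other vertices, is $c$-connected. We regard a
map of $j$-cubes as a $(j+1)$-cube. We use three facts from
\cite[\S\S1--2]{G2}.
\begin{enumerate}
\item[(C1)] Let $\oX\to\oY\to\oZ$ be maps of cubes. If both are
$c$-cartesian, so is the composite. If the composite is $c$-cartesian and
$\oY\to\oZ$ is $(c+1)$-cartesian, then $\oX\to\oY$ is $c$-cartesian. (We
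often take $\oZ=*$.)
\item[(C2)] A map $\oX\to\oY$ is $c$-cartesian if and only if, for each
point of the initial vertex of $\oY$, the cube of fibers is
$c$-cartesian.
\item[(C3)] A strongly cocartesian $j$-cube, $j\geq1$, whose initial
edges are $k_1,\dots,k_j$-connected is $(1-j+\sum k_i)$-cartesian.
\end{enumerate}
We also use two theorems about embeddings.

\begin{thm}[\cite{GW,GK,BW}]\label{thm:GKW}
Let $M$ and $M'$ be $m$-manifolds, with $M$ compact of handle dimension
at most $m-3$. Then $\Emb(M,M')\to\Map(\oE_M,\oE_{M'})$ is an
equivalence.
\end{thm}

\begin{thm}[Goodwillie--Klein \cite{GK}]\label{thm:GK}
Let $Q$ be a compact $d$-manifold, $d\geq4$, containing $j-1\geq0$
disjoint neat arcs. For a set $S$ of these arcs, let $Q_S$ be their
complement. Fix two further points of $\partial Q$. The $j$-cube
\[
S\longmapsto\bigl(\{\text{neat arcs in $Q_S$ joining the two points}\}
\to\{\text{paths in $Q_S$ joining them}\}\bigr)
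\]
is $j(d-3)$-cartesian.
\end{thm}

The second theorem is the case $p=q_i=1$ of the estimate
$d-2p-1+\sum(d-q_i-2)$ comparing embeddings with maps. For $j=1$ it is
general position.

\section{Configurations in a multiplicative module}\label{sec:conf}

In this section we show that removing points from a multiplicative module
has the same homotopical effect as removing them from a manifold. Modules
are now presheaves on $\Disk$, and $d\geq3$.

\begin{notn}
For a finite set $I$, let $P[I]=P(I)_{hO(d)^I}$. Writing $P$ as a colimit
of representable presheaves gives $P[I]\simeq\colim_{U\in\oI_P}C(I,U)$,
where $C(I,U)$ is the ordered configuration space. For $x\in P[I]$ and
$S\subset I$, let $x_S$ be the image of $x$ in $P[S]$. Let $Z(x)$ be the
fiber of $P[I\amalg\{*\}]\to P[I]$ over $x$.
\end{notn}

For multiplicative $P$, the space $P[\emptyset]$ is contractible and
$Z(x_\emptyset)=X$. We use the following fact several times.
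\begin{enumerate}
\item[$(*)$] The connectivity of a map $A\to B$ does not change when we
attach cells of dimension at least $3$ to $A$ and the same cells to $B$.
\end{enumerate}
Indeed, components, fundamental groups, and relative homology with local
coefficients all stay the same.

\begin{prop}\label{prop:cells}
Let $P$ be multiplicative and $x\in P[I]$. There are maps
$S^{d-1}\to Z(x)$ indexed by $I$ such that the cube $S\mapsto Z(x_S)$ is
obtained by attaching $d$-cells along the maps indexed by $I-S$. This
description is natural in $P$.
\end{prop}

\begin{proof}
For a $d$-manifold $U$, let $Y_S(U)\to C(I,U)$ be the bundle whose fiber
over a configuration is $U$ with each point indexed by $S$ replaced by
its sphere of tangent directions. This is natural for embeddings. The
space $Y_S(U)$ is the pushout of $Y_I(U)$ along the projections of the
tangent sphere bundles indexed by $I-S$.

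Take the colimit over $U\in\oI_P$ and then the fiber over $x$, and call
the result $Z_S$. Both steps preserve pushouts. The sphere bundles pull
back to one another along embeddings, so their colimits are sphere
bundles over $P[I]$. Thus $Z_I=Z(x)$, and $Z_S$ is obtained from it by
attaching $d$-cells indexed by $I-S$. Since
$Y_\emptyset(U)=C(I,U)\times U$ and $\oI_P$ is sifted, $Z_\emptyset=X$.

Forgetting the points outside $S$ gives a map $Z_S\to Z(x_S)$, natural in
$S$ and compatible with the spheres indexed by $S$. Attaching cells along
these spheres turns both sides into $X$, by the previous paragraph
applied to $x$ and to $x_S$. By $(*)$ the map is an equivalence.
\end{proof}

\begin{prop}\label{prop:conf}
Let $P'\to P$ be a map of multiplicative modules whose map of underlying
spaces $X'\to X$ is $r$-connected. Let $S$ run over the subsets of a set
$I$ with $i$ elements.
\begin{enumerate}
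\item[(i)] For $i\geq2$, the cube $P(S)$ is $(1+(i-1)(d-2))$-cartesian.
\item[(ii)] For $i\geq1$, the cube $P'(S)\to P(S)$ is
$(r+(i-1)(d-2))$-cartesian.
\item[(iii)] If $X'\to X$ is an equivalence, then so is $P'\to P$.
\end{enumerate}
\end{prop}

\begin{proof}
The cube $BO(d)^S$ is cartesian for $i\geq2$, and its identity map is
always cartesian. By (C1) and (C2) we may replace $P(S)$ by $P[S]$. Apply
(C2) to the map that forgets one element of $I$. In (i) the cubes of
fibers are the $(i-1)$-cubes $Z(x_S)$. By Proposition~\ref{prop:cells}
they are strongly cocartesian with $(d-1)$-connected edges. In (ii) they
are the $i$-cubes $Z'(x_S)\to Z(x_S)$, which are strongly cocartesian by
naturality. The additional initial edge is $r$-connected by $(*)$. Now
apply (C3). Part (iii) follows from (ii) by induction on $i$.
\end{proof}

\section{Handle induction}\label{sec:ind}

We now explain how estimates for disjoint unions of disks give estimates
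for handles. The method is that of Goodwillie and Weiss \cite{GW}. We
include a proof because we need a relative form that applies to functors
other than embedding spaces.

\begin{defn}\label{defn:weiss}
Fix a manifold $Y$ and an integer $k\geq0$. Consider the poset of compact
codimension zero submanifolds of $Y$ of handle dimension at most $k$,
with corners allowed. A \term{Weiss functor} is a contravariant functor
$\Psi$ from this poset to spaces that inverts isotopy equivalences and
has the following property. Let $B=B_0\cup h$ for a handle $h$ of
positive index, and let $C_0,C_1,\dots$ be disjoint closed tubular
neighborhoods of parallel copies of the cocore of $h$. Then
\[
\Psi(B)\longrightarrow\lim_{T}\Psi(B-C_T)
\]
is an equivalence. Here $T$ runs over the nonempty finite subsets of
$\bN$, and $B-C_T$ is the closure of the complement of
$\bigcup_{t\in T}C_t$.
\end{defn}

\begin{example}\label{ex:weiss}
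Every finite configuration in $B$ misses some $C_t$. Descent for the
resulting open covers of configuration spaces gives
$\oE_B\simeq\colim_T\oE_{B-C_T}$. Hence $\Map(\oE_B,P)$ is a Weiss
functor of $B$ for every module $P$. So are the space $\Map(B,X)$ and the
space of bundle maps from $TB$ to a fixed vector bundle. A limit of Weiss
functors is a Weiss functor.
\end{example}

\begin{prop}\label{prop:ind}
Let $\Psi'\to\Psi$ be a map of Weiss functors. Suppose that for each
$i\geq0$ and each disjoint union of $i$ disks, the $(i+1)$-cube obtained
by evaluating on unions of components is $c_i$-cartesian, where
$c_i\leq\infty$ and $c_i-ik\to\infty$. Put
\[
\mu_j=\min_{i\geq j}\,(c_i-(i-j)k).
\]
Let $B$ have handle dimension at most $k$, and let $h_1,\dots,h_j$ be
disjoint handles attached to $B$ inside $Y$, of indices $q_s\leq k$,
where $j\geq0$. Then the $(j+1)$-cube
$\Psi'(B\cup h_S)\to\Psi(B\cup h_S)$ is $(\mu_j-\sum q_s)$-cartesian.
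\end{prop}

\begin{proof}
Note that $\mu_{j+t}-tk$ is at least $\mu_j$ and tends to infinity with
$t$. We induct first on the number of handles of $B$, and then on the
multiset of indices $q_s$, where replacing an index by any number of
smaller ones counts as a decrease.

Suppose that all $q_s$ are zero. If $B$ is empty, the claim is the
hypothesis. Otherwise write $B=B_0\cup h$. By induction the cube for
$B_0$ is $\mu_j$-cartesian, and the map to it from the cube for $B$ is
$(\mu_{j+1}-k)$-cartesian. The claim follows from (C1).

Now suppose that $q=q_1>0$. For $A\subset B\cup h_1$, write $\oY(A)$ for
the $j$-cube $\Psi'(A\cup h_S)\to\Psi(A\cup h_S)$ with
$S\subset\{2,\dots,j\}$. Choose the $C_s$ to be the products of the
cocore of $h_1$ with small boxes lined up in order along a segment in the
core. Let $G_s$ be the corresponding box between $C_s$ and $C_{s+1}$.
Put $A_T=(B\cup h_1)-C_T$ and
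\[
\oY_t=\lim_{\emptyset\neq T\subset\{0,\dots,t\}}\oY(A_T).
\]
Then $\oY_0\simeq\oY(B)$ and $\lim_t\oY_t\simeq\oY(B\cup h_1)$. The map
$\oY_t\to\oY_{t-1}$ is a base change of the gap map, in the $T$
directions, of the cube
\begin{equation}\label{eq:cube}
T\longmapsto\oY(A_{T\cup\{t\}}),\qquad T\subset\{0,\dots,t-1\}.
\end{equation}

To estimate this cube, first consider the one in which $C_0,\dots,C_t$
are all removed and direction $s$ removes $G_s$. The smallest manifold
occurring is isotopy equivalent to $B$, and the $G_s$ are $t$ disjoint
$(q-1)$-handles attached to it. By induction that cube is
$(\mu_{j-1+t}-t(q-1)-\sum_{s\geq2}q_s)$-cartesian. For $s=0,\dots,t-1$ in
turn, restore $C_s\cup G_s$ and let direction $s$ remove $C_s$ instead.
At the moment of this change $C_{s+1}$ is absent and $G_{s-1}$ is present
at every vertex. So removing $C_s\cup G_s$ only lengthens an existing
hole, and is an isotopy equivalence. By the second part of (C1), each
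change lowers the estimate by one. After $t$ changes we find that
\eqref{eq:cube} is $(\mu_{j-1+t}-tq-\sum_{s\geq2}q_s)$-cartesian. For
$t\geq1$ this number is at least $\mu_j-\sum q_s$, and it tends to
infinity. Passing to the limit over $t$ proves the claim.
\end{proof}

\section{The case of codimension at least three}\label{sec:main}

We can now state the main theorem precisely.

\begin{thm}\label{thm:main}
Let $H$ be a compact Lie group and $W$ a representation of dimension
$d\geq3$. The functor $M\mapsto\oE_M$ is an equivalence between
\begin{enumerate}
\item[(i)] the $\infty$-category of compact $H$-framed $d$-manifolds of
handle dimension at most $d-3$ and $H$-framed embeddings, and
\item[(ii)] the $\infty$-category of multiplicative right
$\oD^W_H$-modules whose underlying space is homotopy equivalent to a
finite complex of dimension at most $d-3$.
\end{enumerate}
\end{thm}

Say that $(-)\otimes X$ has a \term{natural multiplicative extension} to
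$\oD^d$-algebras if $X$ underlies a multiplicative right $\oD^d$-module.
Proposition~\ref{prop:sifted} explains the terminology.

\begin{cor}\label{cor:imm}
Let $X$ be a finite complex of dimension $n\leq d-3$. Then $(-)\otimes X$
has a natural multiplicative extension to $\oD^d$-algebras if and only if
$X$ is homotopy equivalent to a parallelizable $d$-manifold. If $X$ is a
closed PL $n$-manifold, this holds if and only if $X$ has a PL immersion
in $\bR^d$. If $X$ is a closed smooth $n$-manifold and $2d\geq3(n+1)$, it
holds if and only if $X$ has a smooth immersion in $\bR^d$.
\end{cor}

\begin{proof}
The first assertion is the theorem for trivial $H$. The manifold $M$ that
the theorem provides has no closed components, so it immerses in $\bR^d$
\cite{Hi}. The homotopy equivalence $X\to M$ is homotopic to a PL
embedding because the codimension is at least three \cite[\S11]{WallS},
and to a smooth embedding when $2d\geq3(n+1)$ \cite{Ha}. Conversely, an
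immersion of $X$ has an abstract regular neighborhood that is immersed in
$\bR^d$ in codimension zero, and so is smooth and parallelized.
\end{proof}

For example, if $n\geq8$ is a power of $2$, then higher Hochschild
homology along $\bR P^n$ has a natural multiplicative extension to
$\oD^{2n-1}$-algebras and none to $\oD^{2n-2}$-algebras.

\begin{rem}
The norm of \cite{BHM} is built from the multiplicative right module
$\oE_{G/H}$ and its $G$-action. The theorem classifies all possible
substitutes when $\dim W\geq\dim G/H+3$. A multiplicative right
$\oD^W_H$-module with $G$-action and underlying space $G/H$ is an
$H$-framed thickening of $G/H$ on which $G$ acts, up to coherent
homotopy, by self-embeddings.
\end{rem}

The rest of the section proves Theorem~\ref{thm:main}. By
Remark~\ref{rem:unframed} and Theorem~\ref{thm:GKW}, it is enough to
realize a multiplicative presheaf $P$ on $\Disk$ whose underlying space
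$X$ is as in (ii). The key step is the following.

\begin{prop}\label{prop:handle}
Let $2\leq k\leq d-3$. Let $M$ be a compact $d$-manifold of handle
dimension at most $k$, and let $f\colon\oE_M\to P$ be a map such that
$M\to X$ is $(k-1)$-connected. Given a map of pairs
$(D^k,S^{k-1})\to(X,M)$, we can attach a $k$-handle to $M$ and extend $f$
over it in such a way that the core represents the given map.
\end{prop}

For a fixed attaching embedding there can be obstructions to extending
$f$. We therefore let the attaching embedding vary. We view the handle as
a ball joined to $M$ by a family of arcs parametrized by $S^{k-1}$, each
with one end free to move in $\partial M$.

\begin{cons}
Let $\Sigma=\partial M$. Let $M'$ be $M$ with an external collar, and let
$D$ be a ball in the interior of the collar, in the component that
contains the image of $S^{k-1}$. Put $P'=\oE_{M'}$. Since
$\oE_M\simeq P'$, we may view $f$ as a map $P'\to P$.

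For a compact codimension zero submanifold $B\subset\partial D$ and an
embedding $\alpha\colon B\to\Sigma$, let $M_\alpha$ be the interior of
$M\cup_\alpha D$. It contains the interior $M_\emptyset$ of $M\amalg D$.
By isotopy extension the $M_\alpha$ form a bundle over $\Emb(B,\Sigma)$,
and restricting $\alpha$ to a smaller $B$ gives an open subset of
$M_\alpha$. Let $\oH(B)$ be the space of pairs consisting of an embedding
$\alpha$ and an extension of $\oE_{M_\emptyset}\to P$ to
$\oE_{M_\alpha}$. In other words, $\oH(B)\to\Emb(B,\Sigma)$ has as its
fiber over $\alpha$ the fiber of
\[
\Map(\oE_{M_\alpha},P)\longrightarrow\Map(\oE_{M_\emptyset},P).
\]
Let $J$ be the fiber of $M\to X$ over the image of $D$. An extension
gives a homotopy between the two maps from $B$ to $X$, so there is a
natural map $\oH(B)\to\Map(B,J)$. Define $\oH'$ and $J'$ in the same way
with $P'$ in place of $P$. The space $J$ is $(k-2)$-connected and $J'$ is
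contractible.
\end{cons}

\begin{prop}\label{prop:Hweiss}
On submanifolds of $\partial D$ of handle dimension at most $k-1$, $\oH$
is a Weiss functor.
\end{prop}

\begin{proof}
Since $k-1\leq\dim\Sigma-3$, the functor $\Emb(-,\Sigma)$ is a Weiss
functor by Theorem~\ref{thm:GKW} and Example~\ref{ex:weiss}. It therefore
suffices to check the two conditions on the fibers over a given $\alpha$.
An isotopy equivalence of the $B$ induces one of the $M_\alpha$. In the
situation of Definition~\ref{defn:weiss}, restricting $\alpha$ to the
$B-C_t$ removes pairwise disjoint closed subsets from $M_\alpha$, and the
argument of Example~\ref{ex:weiss} applies.
\end{proof}

Fix $j\geq1$ disjoint disks in $\partial D$. Write $\oH_j$ and $\oH'_j$
for the $j$-cubes obtained by evaluating $\oH$ and $\oH'$ on their
unions. The next proposition is where the free ends are used. It gives an
estimate that is better by $d-3$ than the one for arcs with both ends
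fixed. A similar gain occurs for concordance embeddings \cite{G1}.

\begin{prop}\label{prop:real}
The cube $\oH'_j$ is $j(d-3)$-cartesian.
\end{prop}

\begin{proof}
Let $Q$ be the collar with the interior of $D$ removed. For a union $B$
of disks, $M_\alpha$ is obtained from $M_\emptyset$ by attaching
$1$-handles. By Theorem~\ref{thm:GKW} and isotopy extension, $\oH'(B)$ is
equivalent to the space of systems of disjoint, normally framed, neat
arcs in $Q$ that run from the centers of the disks to arbitrary points of
$\Sigma$. The framings are prescribed only at the initial ends. They form
a contractible space, and we discard them.

Apply (C2) to the map that forgets the last arc. So fix the first $j-1$
arcs, and for a set $S$ of them let $Q_S$ and $\Sigma_S$ be their
complements in $Q$ and $\Sigma$. We must estimate the $(j-1)$-cube of
spaces of neat arcs in $Q_S$ from a fixed point to an arbitrary point of
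$\Sigma_S$. This maps to the cube $\Pi_S$ of spaces of all such paths.
Applying Theorem~\ref{thm:GK} over each possible endpoint shows that the
map is $j(d-3)$-cartesian.

The space $\Pi_S$ is the fiber of $\Sigma_S\to Q_S$. Restoring an arc
attaches a $(d-1)$-cell to $Q_S$, which we can take to be a small disk in
$\Sigma$ around the endpoint. So the $j$-cube $\Sigma_S\to Q_S$ is
strongly cocartesian. The space $Q$ is obtained from $\Sigma$, up to
homotopy, by wedging on $S^{d-1}$, so by $(*)$ all initial edges are
$(d-2)$-connected. By (C3) and (C2), the cube $\Pi_S$ is
$(1+j(d-3))$-cartesian. Now apply (C1).
\end{proof}

\begin{prop}\label{prop:rel}
The map $\oH'_j\to\oH_j$ is $(k-2+(j-1)(d-3))$-cartesian. For a single
disk $B$, the map $\oH'(B)\to\oH(B)\times_JJ'$ is $(d-4)$-connected.
\end{prop}

\begin{proof}
Both $\oH'$ and $\oH$ lie over $\Emb(-,\Sigma)$, so by (C1) and (C2) we
may fix $\alpha$. We then have $j$ disjoint $1$-handles attached to
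$M\amalg D$. Apply Proposition~\ref{prop:ind} to
\[
\Map(\oE_{(-)},P')\longrightarrow\Map(\oE_{(-)},P).
\]
By Proposition~\ref{prop:conf}(ii) we can take $c_0=\infty$ and
$c_i=k-1+(i-1)(d-2)$ for $i\geq1$. Since $k<d-2$, we have $\mu_j=c_j$, and
$\mu_j-j$ is the number in the statement. Passing to fibers over the
given maps out of $\oE_{M_\emptyset}$ preserves the estimate.

For the second assertion, apply Proposition~\ref{prop:ind} instead to
\[
\Map(\oE_{(-)},P')\longrightarrow
\Map(\oE_{(-)},P)\times_{\Map(-,X)}\Map(-,M').
\]
This map is an equivalence on one disk, because a map of principal
$O(d)$-bundles is a pullback. So now $c_0=c_1=\infty$. The $c_i$ for
$i\geq2$ are unchanged by (C1), because the cubes $X^S$ and $(M')^S$ are
cartesian. Thus $\mu_1=c_2-k=d-3$, and one $1$-handle gives the estimate
$d-4$. Pass to fibers as before.
\end{proof}

\begin{prop}\label{prop:abs}
For $j\geq1$, the map from $\oH_j$ to the cube $S\mapsto J^S$ is
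$(k-1+(j-1)(d-3))$-cartesian.
\end{prop}

\begin{proof}
Let $B$ be one disk. The space $\oH'(B)$ is $(d-4)$-connected by
Proposition~\ref{prop:real}. By Proposition~\ref{prop:rel}, so is the
fiber of $\oH(B)\to J$. Since $J$ is connected, this map is
$(d-3)$-connected. This proves the case $j=1$ and shows that $\oH(B)$ is
connected.

For $j\geq2$ the cube $J^S$ is cartesian, so it suffices to estimate
$\oH_j$ itself. We induct on $j$. Let $A\to L$ and $A'\to L'$ be the gap
maps of $\oH_j$ and $\oH'_j$, and consider
\[
A'\longrightarrow A\times_LL'\longrightarrow L'.
\]
The first map is $(k-2+(j-1)(d-3))$-connected and the composite is
$j(d-3)$-connected. Since $k-1\leq d-3$, the second map is
$(k-1+(j-1)(d-3))$-connected. The space $L$ is built from a point by base
changes of gap maps of smaller cubes $\oH_i$. These are $1$-connected by
induction, so $L$ is connected. As $L'$ is nonempty, $A\to L$ has the
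same fibers as $A\times_LL'\to L'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:handle}]
By Proposition~\ref{prop:Hweiss} we can apply Proposition~\ref{prop:ind}
to $\oH\to\Map(-,J)$, with $k-1$ in place of $k$. By
Proposition~\ref{prop:abs} we can take $c_0=\infty$ and
$c_i=k-1+(i-1)(d-3)$ for $i\geq1$. Then
\[
c_i-i(k-1)=(i-1)(d-2-k),
\]
which is nonnegative and tends to infinity. So $\mu_0=0$. Taking for $B$
a tubular neighborhood $S^{k-1}\times D^{d-k}$ of a standard sphere in
$\partial D$, we find that $\oH(B)\to\Map(S^{k-1},J)$ is surjective on
components. The given map of pairs determines a component of the target.
A point of $\oH(B)$ over it is the required handle and extension, since
for this $B$ the manifold $M\cup_\alpha D$ is $M$ with a $k$-handle
attached.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $X$ is a finite CW complex of dimension at most $d-3$.
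The principal bundle $P(1)\to X$ determines a vector bundle $\xi$ of rank
$d$. Let $M_1$ have a $0$-handle for each $0$-cell of $X$ and a
$1$-handle for each $1$-cell. Attach the $1$-handles according to
$w_1(\xi)$, so that the equivalence from $M_1$ to the $1$-skeleton is
covered by a bundle map $TM_1\to\xi$.

We claim that this bundle map comes from a map $\oE_{M_1}\to P$. Consider
the natural map from $\Map(\oE_{(-)},P)$ to the space of bundle maps into
$\xi$. By Proposition~\ref{prop:conf}(i), its cubes on $i$ disks are
$c_i$-cartesian, with $c_0=c_1=\infty$ and $c_i=1+(i-1)(d-2)$ otherwise.
Proposition~\ref{prop:ind}, with $k=\min(1,d-3)$, gives $\mu_0\geq1$ and
proves the claim.

Now treat the remaining cells of $X$ one at a time, in order of
dimension. Suppose that we have $\oE_M\to P$ identifying $M$, up to
homotopy, with a subcomplex of $X$ that lies between the $(k-1)$-skeleton
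and the $k$-skeleton, and that $M$ has one handle for each cell. Then
$M\to X$ is $(k-1)$-connected, and Proposition~\ref{prop:handle} adds a
handle for the next $k$-cell. After finitely many steps $M\to X$ is an
equivalence. By Proposition~\ref{prop:conf}(iii), so is $\oE_M\to P$.
\end{proof}

\section{The case of norms}\label{sec:norm}

In this section we find necessary conditions for extending the genuine
equivariant norm. Let $H$ be a closed subgroup of a compact Lie group
$G$, and let $V=T_{eH}G/H$. Write $\Sp^G$ for genuine $G$-spectra. Write
$\Com_H$ and $\Alg_W$ for the $\infty$-categories obtained by inverting
the genuine weak equivalences of commutative rings and of
$\oD_W$-algebras in orthogonal $H$-spectra. The \term{commutative norm}
$N_H^G$ is the left adjoint of the restriction $\Com_G\to\Com_H$.

\begin{thm}\label{thm:norm}
Suppose that $N_H^G\colon\Com_H\to\Sp^G$ factors, up to natural
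equivalence, through the forgetful functor $\Com_H\to\Alg_W$.
\begin{enumerate}
\item[(i)] For every closed subgroup $K$ of $H$, $\dim V^K\leq\dim W^K$.
\item[(ii)] If $K$ is normal of prime index in a closed subgroup $K'$ of
$H$, then $\dim V^K-\dim V^{K'}\leq\dim W^K-\dim W^{K'}$.
\item[(iii)] If $\dim W=\dim V$, then $\dim W^K=\dim V^K$ for every
finite $K$, and $W\cong V$ as representations of the identity component
of $H$.
\end{enumerate}
\end{thm}

The constructions below serve in two situations. In this section
$N=N_H^G$ and $LA=G_+\sma_HA$. In the next section the groups are
trivial, $N=(-)\otimes X$ for a finite complex $X$, and $LA=X_+\sma A$.
In both cases $N$ and $L$ are left adjoint, on commutative rings and on
spectra respectively, to the same lax symmetric monoidal functor. We
write $F$ for the given extension of $N$ to $\Alg_W$, and we omit
$\Sigma^\infty$ from the notation. For a representation $Y$, let $Y_q$ be
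the orthogonal complement of the diagonal in $Y^q$, with its
$\Sigma_q$-action.

The following construction produces little disk algebra maps between
commutative rings. It is in the spirit of the triviality of the cochains
on a $d$-sphere as a little $d$-disk algebra \cite{HL}.

\begin{cons}\label{cons:f}
For a based $H$-CW complex $A$, let $\Lambda A=S^0\vee A$ be the
square-zero commutative monoid under smash product. Let $E=\oD_W(1)$, the
$H$-contractible space of little disks $v\mapsto z+rv$, and let
$\Lambda'A=S^0\vee(E_+\sma A)$. This is a $\oD_W$-algebra: an operation
with exactly one input in $E_+\sma A$ acts by composition of little
disks, and an operation with two or more such inputs gives the base
point. The projection $u\colon\Lambda'A\to\Lambda A$ is an algebra map
and an $H$-homotopy equivalence.

For $q\geq2$, define $t\colon E^q\to W_q$ by projecting the tuple of
centers $(z_1,\dots,z_q)$ to $W_q$ and dividing by the smallest radius.
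(If $W=0$, put $t=0$.) Composing all $q$ disks with one little disk does
not change $t$. If two of the disks have disjoint interiors, then
$|t|\geq\sqrt2$. So, writing $S^{W_q}=W_q/\{|t|\geq1\}$, we get a
$\Sigma_q$-equivariant algebra map
\[
c_q\colon(\Lambda'A)^{\sma q}\longrightarrow\Lambda(S^{W_q}\sma A^{\sma q})
\]
that is given by $t$ on the top summand, preserves the unit, and
collapses the other summands. Inverting $u^{\sma q}$ gives a map
$f_q\colon(\Lambda A)^{\sma q}\to\Lambda(S^{W_q}\sma A^{\sma q})$ in
$\Fun(B\Sigma_q,\Alg_W)$.
\end{cons}

Let $\delta\colon\Lambda(A^{\sma q})\to(\Lambda A)^{\sma q}$ be the map of
commutative monoids that includes the top summand, and let
$e\colon S^0\to S^{W_q}$ be the inclusion. The diagonal $E\to E^q$ lifts
$\delta$ to an algebra map
$\Lambda'(A^{\sma q})\to(\Lambda'A)^{\sma q}$, and $t$ vanishes on the
diagonal. Hence, $\Sigma_q$-equivariantly,
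\begin{equation}\label{eq:fdelta}
f_q\circ\delta\simeq\Lambda(e\sma1).
\end{equation}

The adjunctions give a natural map of spectra
$\iota\colon LA\to N\Lambda A$ and a natural ring map
$N\Lambda A\to\Lambda LA$. Let $\pi\colon N\Lambda A\to LA$ be the latter
followed by the projection, so that $\pi\iota\simeq1$. Define
\begin{multline*}
\gamma_q\colon(LA)^{\sma q}\xrightarrow{\iota^{\sma q}}(N\Lambda A)^{\sma q}
\longrightarrow N((\Lambda A)^{\sma q})\\
\xrightarrow{F(f_q)}N\Lambda(S^{W_q}\sma A^{\sma q})
\xrightarrow{\ \pi\ }L(S^{W_q}\sma A^{\sma q}),
\end{multline*}
where the unlabeled map is the product. Let
$\Delta\colon L(A^{\sma q})\to(LA)^{\sma q}$ be the diagonal.

\begin{prop}\label{prop:gysin}
In $\Fun(B\Sigma_q,\Sp^G)$ we have $\gamma_q\circ\Delta\simeq L(e\sma1)$.
\end{prop}

\begin{proof}
The unit of the adjunction defining $N$ is a map of commutative rings. So
$\Delta$ followed by the first two maps in $\gamma_q$ is
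$N(\delta)\circ\iota$, as one sees by comparing adjoints. By
\eqref{eq:fdelta}, $F(f_q)\circ N(\delta)\simeq N\Lambda(e\sma1)$. Now
use the naturality of $\iota$ and $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Embed $G/H$ in a representation $U$ of $G$, write $U=V\oplus V'$ over
$H$, and take $A=S^{V'}$. Let $\tau\colon S^U\to LA$ be the
Pontryagin--Thom map. Collapsing onto a neighborhood of $eH$ gives
$H$-maps $\omega\colon LA'\to S^V\sma A'$, natural in $A'$, and
$\omega\tau$ is an $H$-homotopy equivalence \cite[II.5--6]{LMS}. For a
prime $p$, consider the map
\[
\beta=\omega\circ\gamma_p\circ\tau^{\sma p}\colon
S^{U\oplus U_p}\longrightarrow S^{U\oplus V'_p\oplus W_p}
\]
in $\Fun(BC_p,\Sp^H)$. The restriction of $\tau^{\sma p}$ to the diagonal
$S^U$ factors through $\Delta$. By Proposition~\ref{prop:gysin}, the
restriction of $\beta$ to $S^U$ is therefore $\omega\tau$ followed by the
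inclusion.

Let $K'=K$, or let $K$ be normal of index $p$ in $K'$, and put
$\Gamma=K'/K$. Take geometric $K$-fixed points and then mod $p$ Borel
cohomology for $\Gamma\times C_p$. Writing $\chi$ for Euler classes, we
find that $\chi(U_p^K)=\chi(V'^K_p)\chi(V_p^K)$ divides
$\chi(V'^K_p)\chi(W_p^K)$. We work modulo nilpotents, where the
cohomology ring is a polynomial ring and these classes are nonzero. Thus
\[
\chi(V_p^K)\text{ divides }\chi(W_p^K).
\]
Comparing degrees gives (i). If $\Gamma\cong C_p$, let $s$ and $y$ be the
polynomial generators for $\Gamma$ and $C_p$. For a real representation
$Y$ of $\Gamma$, the class $\chi(Y_p)$ for $p=2$, and its square for $p$
odd, is a unit times
\[
y^{(p-1)\dim Y^\Gamma}\,(y^{p-1}-s^{p-1})^{\dim Y-\dim Y^\Gamma}.
\]
The two factors are coprime, so divisibility gives (ii).

For (iii), the function $\dim W^K-\dim V^K$ is nonnegative by (i) and
vanishes for trivial $K$. By (ii) it vanishes for all finite abelian $K$.
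By Artin induction it then vanishes for all finite $K$. Torsion elements
are dense in every closed subgroup of a maximal torus $T$, so it vanishes
for those subgroups as well. Irreducible real representations of $T$ are
determined by their kernels, so these dimensions determine all
multiplicities. Hence $W\cong V$ over $T$, and therefore over the
identity component of $H$.
\end{proof}

\section{The case of codimension zero}\label{sec:closed}

We finish by applying the maps $\gamma_q$ to higher Hochschild homology.
The extensions considered here need be defined only on spectra and need
not preserve any colimits.

\begin{thm}\label{thm:closed}
Let $X$ be a connected finite complex and $d\geq1$. Suppose that
$(-)\otimes X$, as a functor from commutative ring spectra to spectra,
extends to a functor $F$ on $\oD^d$-algebras.
\begin{enumerate}
\item[(i)] Then $H^i(X;\bF_p)=0$ for all $i>d$ and all primes $p$.
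\end{enumerate}
Suppose in addition that $F$ extends $(-)\otimes X$ as a symmetric
monoidal functor and that $H_d(X;\bZ)\neq0$.
\begin{enumerate}
\item[(ii)] The integral cohomology of $X$ satisfies Poincar\'e duality
in dimension $d$, the fundamental class is stably spherical, and the
Euler characteristic is zero.
\item[(iii)] If $d$ is odd and $d\neq1,3,7$, then
$\sum_{i<d/2}\dim H^i(X;\bF_2)$ is even.
\item[(iv)] If $d$ is odd and $X$ is simply connected, then $X$ is
homotopy equivalent to a closed parallelizable $d$-manifold.
\end{enumerate}
\end{thm}

Factorization homology gives the converse of (iv). Parts (ii) and (iii)
show that for $d\geq1$ the functor $(-)\otimes S^d$ has a symmetric
monoidal extension to $\oD^d$-algebras exactly when $d$ is $1$, $3$, or
$7$. Part (i) removes the codimension hypothesis from
Theorem~\ref{thm:main} at the cost of three dimensions.

\begin{cor}\label{cor:stab}
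Let $P$ be a multiplicative right $\oD^d$-module whose underlying space
is a simply connected finite complex. Then the restriction of $\int_P$ to
$\oD^{d+3}$-algebras is factorization homology over a parallelized
$(d+3)$-manifold.
\end{cor}

\begin{proof}
By (i), the underlying space is homotopy equivalent to a finite complex
of dimension at most $d$. The restriction of $\int_P$ is given by the
induced $\oD^{d+3}$-module. This has the same underlying space and is
multiplicative by Proposition~\ref{prop:sifted}, so
Theorem~\ref{thm:main} applies.
\end{proof}

For the proof of the theorem we take $W=\bR^d$ and $A=S^0$, so that
$\gamma_q$ is a stable map $X^q_+\to X_+\sma S^{W_q}$. We write $\Lambda$
and $\Lambda'$ for $\Lambda S^0$ and $\Lambda'S^0$.

\begin{prop}\label{prop:top}
Part (i) holds. Moreover, for every nonzero $z\in H_d(X;\bF_p)$, the map
$\gamma_p$ is nonzero on $z^{\otimes p}$.
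\end{prop}

\begin{proof}
Let $m$ be the top degree of $H^*(X;\bF_p)$. Choose a homogeneous basis
$\{x_i\}$ containing a given nonzero class $x$ of degree $m$. Let
$\varepsilon\in H^{p-1}(BC_p)$ be the Euler class of the reduced regular
representation. Pulling back the product of $x$ and the Thom class along
$\gamma_p$ gives a class $w\in H^*_{C_p}(X^p)$. By
Proposition~\ref{prop:gysin}, $\Delta^*w=x\otimes\varepsilon^d$.

Modulo transfers, which $\Delta^*$ kills, we have
$w=\sum\mathcal P(x_i)b_i$, where $\mathcal P$ is the total power
operation and $b_i\in H^*(BC_p)$. The class $\Delta^*\mathcal P(x_i)$ is
a nonzero multiple of $x_i\otimes\varepsilon^{|x_i|}$ plus terms of
higher degree in $X$ \cite[VII]{SE}. Considering the $x_i$ of least
degree with $b_i\neq0$, we see that only $x_i=x$ occurs, and that its
coefficient $b$ satisfies $\varepsilon^mb=\varepsilon^d$ up to a unit.
Hence $m\leq d$. If $m=d$, then $b$ is a nonzero scalar. Transfers vanish
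on $z^{\otimes p}$, so
$\langle w,z^{\otimes p}\rangle=\pm b\langle x,z\rangle^p$, which is
nonzero for a suitable $x$.
\end{proof}

\begin{prop}\label{prop:frob}
Suppose that the extension is symmetric monoidal. Then,
nonequivariantly and up to homotopy, $\gamma_2$ is a map of
$X_+$-comodules in each variable, and $\gamma_q$ factors through
$\gamma_2\sma1$.
\end{prop}

\begin{proof}
For a commutative monoid $\Pi$ in based CW complexes, $N\Pi$ is the
realization of $\Pi^{\sma X_\bullet}$, where $X_\bullet$ is a finite
simplicial set modeling $X$. So $N\Lambda A$ is a wedge indexed by the
number of factors lying in $A$, which we call the weight. The maps
$\iota$ and $\pi$ are the inclusion and projection of weight one.

Let $y$ be the generator of $\Lambda$, and let
$\kappa\colon\Lambda A\to\Lambda A\sma\Lambda$ be the monoid map
$a\mapsto a\sma y$. The same formula defines an algebra map on
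$\Lambda'A$, and $c_2$ commutes with these maps. Thus
$\kappa f_2=(f_2\sma1)(1\sma\kappa)$. Put
$\phi=F(f_2)(\iota\sma\iota)$, so that $\gamma_2=\pi\phi$. Applying $F$
and using monoidality gives
\[
N(\kappa)\,\phi=(\phi\sma\iota)(1\sma\Delta).
\]
The map $N(\kappa)$ sends weight $n$ to weight $(n,n)$. Composing with
$1\sma\pi$ therefore gives
\[
(\iota\sma1)\,\Delta\,\gamma_2=(\phi\sma1)(1\sma\Delta).
\]
Composing further with $\pi\sma1$ gives the comodule identity in the
second variable, and the first variable is treated in the same way.
Collapsing the last factor $X_+$ instead gives $\phi=\iota\gamma_2$.

Given this last equation, the second assertion follows once we know that
$f_q$ factors through $f_2\sma1$. Let $T=E^2/\{|t|\geq1\}$, and make
$S^0\vee T$ a $\oD^d$-algebra in the same way as $\Lambda'$. Adding more
disks cannot decrease $|t|$, so $c_q$ factors through the quotient
algebra $(S^0\vee T)\sma(\Lambda')^{\sma(q-2)}$. It remains to see that
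$t\colon T\to S^{W_2}$ is an equivalence. A pair of disks is determined
by $t$, the midpoint $v$ of the centers, and the radii $r_1,r_2$. For
fixed $t$, the condition that both lie in the unit disk has the form
$\nu_t(v,r_1,r_2)\leq1$, where $\nu_t$ is positive, continuous, and
homogeneous of degree one. Radial rescaling identifies $E^2$, over $W_2$,
with the product of $W_2$ and the convex set $\{\nu_0\leq1\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
We first prove (ii). By (i) the group $H_d(X;\bZ)$ is free, so
$H_d(X;\bF_p)$ contains a nonzero class $z$ for every $p$. Let $m$ be the
product on mod $p$ homology induced by $\gamma_2$. By
Propositions~\ref{prop:top} and~\ref{prop:frob}, $m(z,z)\neq0$, and $m$
is linear over $H^*(X)$ in each variable. Since $X$ is connected, the
degree zero endomorphism $m(z,-)$ is multiplication by a scalar
$\lambda$, and $\lambda\neq0$.

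Let $U\colon X^2_+\to S^{W_2}$ be $\gamma_2$ followed by the collapse of
$X$, and let $\psi\colon H_*(X)\to H^{d-*}(X)$ be the slant product with
$U$. Then $\psi(a\cap z)=\pm\lambda a$ for all $a$. Counting dimensions
shows that $\psi$ and the cap product with $z$ are isomorphisms. As this
holds for every $p$, the space $X$ satisfies integral Poincar\'e duality,
and $U$ is a Spanier--Whitehead duality. The dual of $X_+\to S^0$ is a
stable map $\zeta\colon S^d\to X_+$ carrying a fundamental class. The
cohomology class of $U$ is the diagonal class up to sign. Its restriction
to the diagonal is zero by Proposition~\ref{prop:gysin}, so the Euler
characteristic vanishes.

For (iii) we use the $C_2$-action. By Proposition~\ref{prop:gysin}, the
difference between $U$ and the constant map $e$ vanishes equivariantly on
the diagonal. It therefore extends over the finite free based
$C_2$-complex $X^2/X$. For maps out of such a complex the norm from
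homotopy orbits to homotopy fixed points is an equivalence. We obtain a
class
\[
\theta\in\pi_0\bigl(\Map(X^2_+,S^{W_2})_{hC_2}\bigr),
\]
where $\Map$ now denotes the function spectrum, whose transfer is $U$ and
whose restriction to the diagonal is zero. Let $\{x_i\}$ and $\{x_i^*\}$
be dual bases of $H^*(X;\bF_2)$. Since the transfer is
$\sum x_i\otimes x_i^*$, the mod $2$ Hurewicz image of $\theta$ has the
form
\[
\sum_{|x_i|<d/2}e_0\otimes x_i\otimes x_i^*
+\sum_{|x_i|>d/2}a_i\,e_{2|x_i|-d}\otimes x_i\otimes x_i
\]
in the usual notation for the homology of an extended square. Restrict to
the diagonal and take the component in $H_0(BC_2)\otimes H^d(X)$. Each
term of the first sum contributes the top class. A term of the second sum
contributes
\[
a_i\,x_i\cup_{2|x_i|-d}x_i=a_i\,Sq^{d-|x_i|}x_i.
\]
Since the fundamental class is stably spherical, this is zero unless
$|x_i|=d$. So the sum in (iii) is congruent mod $2$ to the coefficient
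$a_i$ of the top class. Restricting $\theta$ along $\zeta\sma\zeta$ gives
a stable map $S^d\to(BC_2)_+$ whose mod $2$ Hurewicz image is this
coefficient. It is zero unless $d$ is $1$, $3$, or $7$, by the Hopf
invariant one theorem \cite{Ad}.

Finally we prove (iv). The case $d=1$ does not occur, and for $d=3$ part
(ii) gives $X\simeq S^3$. For odd $d\geq5$, part (ii) says that $X$ is a
simply connected Poincar\'e complex with trivial Spivak fibration. By the
Browder--Novikov theorem \cite{Br}, it is homotopy equivalent to a closed
stably parallelizable manifold. Such a manifold is parallelizable if
$d=7$ or if the sum in (iii) is even \cite{BK}.
\end{proof}

\end{document}
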